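\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{mathtools}
\usepackage[hidelinks]{hyperref}

\calclayout

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{assumption}{Assumption}[section]

\newcommand\R{\mathbb R}
\newcommand\cL{\mathcal L}
\newcommand\bS{\mathbb S}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator{\supp}{supp}

\title[Partial regularity for compressible flows]{Lam\'e system with rough coefficients and partial regularity for compressible Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{35B65; 35Q30; 76N10.}
\keywords{Partial regularity, Compressible Navier-Stokes equations, Suitable weak solution, Lam\'e system, Effective viscous flux.}

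\begin{document}

\begin{abstract}
We prove a Caffarelli-Kohn-Nirenberg type theorem for the three-dimensional compressible Navier-Stokes equations with constant viscosities and pressure $\rho^\gamma$, $\gamma>3$. For every suitable weak solution, the singular points lying away from vacuum form a set of zero $(1+3/\gamma)$-dimensional parabolic Hausdorff measure. Near all other points away from vacuum, the density is bounded and the velocity is H\"older continuous. No upper bound or regularity of the density is assumed. The proof compares the flow with solutions of a parabolic Lam\'e system with measurable coefficients, using estimates that are uniform in the density contrast. As an application, we obtain a partially regular weak solution for all initial data of finite energy.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the regularity of viscous compressible flows with large data. In three space dimensions, the density $\rho$ and the velocity $u$ of a barotropic fluid obey the balance of mass
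\begin{align}\label{mass}
\partial_t\rho+\divg(\rho u)=0
\end{align}
and the balance of momentum
\begin{align}\label{momentum}
\partial_t(\rho u)+\divg(\rho u\otimes u)-\cL u+\nabla P=0.
\end{align}
Here $P=\rho^\gamma$ is the pressure, and $\cL=\mu\Delta+(\lambda+\mu)\nabla\divg$ is the Lam\'e operator with constant coefficients $\mu>0$, $3\lambda+2\mu\ge0$.

Global weak solutions to \eqref{mass}$\&$\eqref{momentum} were constructed by Lions \cite{Lions} for $\gamma\ge9/5$, and by Feireisl et al. \cite{FNP} for $\gamma>3/2$. Recently, Hong et al. \cite{HPZ} reached $\gamma>4/3$ on the torus. These constructions give the energy bounds and a small gain of integrability for the density. Better regularity has required further hypotheses. Hoff \cite{Hoff} treated bounded densities with small energy. Desjardins \cite{Des} treated, for a short time and $\gamma>3$, bounded initial densities with $H^1$ initial velocities. The continuation criteria in \cite{HLX,SWZ} take an upper bound on the density as an assumption. For certain smaller values of $\gamma$, Merle et al. \cite{MRRS} showed that the density of a smooth solution can become infinite.

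For incompressible flows, the size of the singular set was first estimated by Scheffer \cite{Sch}. Caffarelli, Kohn and Nirenberg \cite{CKN} proved that it has zero one-dimensional parabolic Hausdorff measure (see also \cite{Lin}). We know of no counterpart for \eqref{mass}$\&$\eqref{momentum} in the literature. The dimension estimates of Hu \cite{Hu} concern the set on which approximate solutions concentrate, and not the regularity of their limit.

Let us call a point regular if, in a neighborhood of it, $\rho$ is bounded and $u$ is H\"older continuous. Let $\Sigma$ be the set of the remaining points, and let $\mathcal V$ be the set of points near which $\rho$ has no positive lower bound. {\it Our main result, Theorem \ref{main}, states that for $\gamma>3$ every suitable weak solution to \eqref{mass}$\&$\eqref{momentum} satisfies}
\begin{align}\label{headline}
\mathcal P^{1+3/\gamma}(\Sigma\setminus\mathcal V)=0,
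\end{align}
where $\mathcal P^s$ is the parabolic Hausdorff measure. Suitable weak solutions exist for all data of finite energy (Theorem \ref{existence}).

The exponent comes from the scaling of the system. A pressure of size $1/\tau$ relaxes in time $\tau$, and an event of critical size on this time scale dissipates the energy $\tau^\sigma$, where
\begin{align}\label{sigma}
\sigma\vcentcolon=\frac12+\frac3{2\gamma}.
\end{align}
A parabolic cylinder of duration $\tau$ has radius $\tau^{1/2}$, whence the dimension $2\sigma=1+3/\gamma$. It tends to the exponent of \cite{CKN} as $\gamma\to\infty$. The condition $\gamma>3$ says that $\sigma<1$, and it also makes the energy flux integrable. It includes the exponent $\gamma\approx7$ used for water, but not the exponents of ideal gases. We claim nothing for $\gamma\le3$ or at points of $\mathcal V$, where the momentum equation is no longer parabolic.

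The linear model behind our proof is the Lam\'e system
\begin{align}\label{model}
\rho\,\partial_tu-\cL u=f
\end{align}
with a merely measurable coefficient. For a time-independent $\rho$ bounded from above and below, Xu \cite{Xu} proved Gaussian and $C^{1,\alpha}$ bounds for the fundamental matrix of \eqref{model}, and went on to solve a pressureless system with small velocity. His observation that \eqref{model} is smoothing however much the density oscillates is our starting point. In the present problem, however, $\rho$ is not known to be bounded. The continuity equation does not smooth it, and the ratio between its critical size and its lower bound tends to infinity at small scales.

We deal with this in three steps. First, we compare $u$ with a solution to a Lam\'e system in which the density and the pressure are truncated. The part of the internal energy above the truncation level is put into the relative energy. The comparison is uniform in the density contrast and its error is superlinear, which leads to $u\in L^q_tH^1_x$ for all finite $q$ and $P\in L^\infty_tL^2_x$. Second, we use the damping effect of the pressure to pass from these bounds to $\rho\in L^\infty$. Third, we show that small dissipation alone forces the scaled pressure to become small. This step is needed because $P$ is not known to be square integrable.

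Several tools are borrowed. The effective viscous flux and the test functions $\nabla\Delta^{-1}b(\rho)$ come from \cite{Hoff,Lions,FNP}. The quantity $(\lambda+2\mu)\log\rho+\Delta^{-1}\divg(\rho u)$ is used in \cite{Lions,Des}. Removing from $u$ the elliptic response to the pressure is an idea of \cite{Hoff2,Has}. The relative energy method for compressible flows is developed in \cite{Ger,FJN}. Frames that follow the mean flow appear in \cite{Vas}, and our final compactness argument is modeled on \cite{Lin}.

The rest of the paper has five sections. Section \ref{prelim} contains the definitions and the basic estimates. In Section \ref{approx}, we carry out the comparison with the Lam\'e system and iterate it. Section \ref{epsreg} gives an $\eps$-regularity theorem at one scale. We prove \eqref{headline} in Section \ref{partial}, and construct suitable weak solutions in Section \ref{application}.

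\bigskip

\noindent{\bf Notations:} We always assume $\gamma>3$ and put $\nu=\lambda+2\mu$ and $\bS(u)=\mu\nabla u+(\lambda+\mu)(\divg u)\mathrm{Id}$. Unless stated otherwise, constants $C,c,N$ depend only on $\gamma,\mu,\lambda$, and $C_\eta$ stands for $C\eta^{-N}$. The ball of radius $R$ centered at the origin is $B_R$. Spatial norms are taken on the ball under consideration, $\|\cdot\|_q$ is the $L^q$-norm, and
\begin{align*}
\|u\|_*\vcentcolon=\|\nabla u\|_2+\|u\|_6.
\end{align*}
We write $L^r(L^q)$ for $L^r_tL^q_x$. For $K>0$, we set
\begin{align*}
P_K=\min(P,K),\qquad P^K=P-P_K,\qquad H^K=\rho\int_0^\rho\frac{(s^\gamma-K)_+}{s^2}\,ds.
\end{align*}
Then $0\le H^K\le CP^K$, and $H^K\ge cP$ where $P\ge2K$.

\section{Preliminaries}\label{prelim}

\subsection{Suitable weak solutions}

\begin{definition}\label{suitable}
Let $\mathcal O\subset\R\times\R^3$ be open. We call $(\rho,u)$ a weak solution in $\mathcal O$ if, locally in $\mathcal O$,
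\begin{align*}
0\le\rho\in L^\infty(L^\gamma),\qquad u\in L^2(H^1),\qquad\sqrt\rho\,u\in L^\infty(L^2),
\end{align*}
and \eqref{mass}$\&$\eqref{momentum} hold in the sense of distributions. The vacuum set $\mathcal V$ consists of the points having no neighborhood on which the essential infimum of $\rho$ is positive. The solution is suitable if, in the open set $\mathcal O\setminus\mathcal V$,
\begin{align}\label{LEI}
\partial_te+\divg\big((e+P)u-\bS(u)u\big)+\bS(u):\nabla u\le0,\qquad e=\frac12\rho|u|^2+\frac P{\gamma-1}.
\end{align}
A point is regular if, in a neighborhood of it, $\rho\in L^\infty$ and $u\in C^{\alpha/2,\alpha}_{t,x}$ for every $\alpha<1$. The singular set $\Sigma$ is the complement of the set of regular points.
\end{definition}

Locally, $\rho|u|^2\in L^\infty(L^1)\cap L^1(L^{3/2})\subset L^2(L^{6/5})$. We also have $P\in L^{4/3}_{loc}$ (see \cite{Lions}, or Lemma \ref{flux} below). Hence $P\in L^2(L^{6/5})$ locally, because
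\begin{align}\label{interp}
\|f\|_{6/5}^2\le\|f\|_1^{2/3}\|f\|_{4/3}^{4/3}.
\end{align}
So all terms in \eqref{LEI} make sense. Since $\rho\in L^2_{loc}$, the theory of DiPerna and Lions \cite{DL} gives
\begin{align}\label{renorm}
\partial_tb+\divg(bu)+(\rho b'-b)\divg u=0
\end{align}
for every locally Lipschitz, piecewise $C^1$ function $b=b(\rho)$ with $|b|+|\rho b'|\le C(1+\rho^{\gamma/2})$. We call such a function {\it admissible} if moreover $|\rho b'|\le Cb$.

We need moving frames. Let $X(t)$ be an $H^1$ curve and $m=X'$. In the coordinate $x-X(t)$, write $u$ for the velocity relative to the frame, so that $\tilde u=u+m(t)$ is the original velocity. Then \eqref{renorm} is unchanged, and
\begin{align}\label{frame}
\partial_t\rho+\divg(\rho u)=0,\qquad\partial_t(\rho\tilde u)+\partial_j(\rho\tilde uu_j)-\cL u+\nabla P=0.
\end{align}
The inequality \eqref{LEI} becomes
\begin{align}\label{LEIframe}
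\partial_te+\divg\big(eu+P\tilde u-\bS(u)\tilde u\big)+\bS(u):\nabla u\le0,\qquad e=\frac12\rho|\tilde u|^2+\frac P{\gamma-1}.
\end{align}
Both \eqref{frame} and \eqref{LEIframe} persist if a constant vector is added to $m$. We refer to $(\rho,u,m)$ as a (suitable) solution to \eqref{frame}. The frame is inertial if we can take $m=0$.

For $\tau>0$ and $\ell=\tau^{(\gamma+1)/(2\gamma)}$, the equations are invariant under
\begin{align}\label{scaling}
(\rho,u,m)\mapsto\big(\tau^{1/\gamma}\rho,\ \tau\ell^{-1}u,\ \tau\ell^{-1}m\big)(\tau t,\ell x).
\end{align}
This maps $(-\tau,\tau)\times B_r$ to $(-1,1)\times B_R$ with $R=r/\ell$. Since $\ell^3=\tau^{1+\sigma}$, the quantities
\begin{align*}
\tau^{-\sigma}\int\|u\|_*^2\,dt,\qquad\tau^{-\sigma}\iint PP_{A/\tau},\qquad\tau^{-1/\gamma}\int|m|^2\,dt,\qquad\frac{\rho r^2}\tau
\end{align*}
become $\int\|u\|_*^2dt$, $\iint PP_A$, $\int|m|^2dt$ and $\rho R^2$, respectively.

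\subsection{Pressure and energy estimates}
Let $(\rho,u,m)$ solve \eqref{frame} in $(-1,1)\times B_R$, where $R\ge1$. Let $0<\eta\le1/2$, and let $0\le\chi\le1$ be a cutoff function supported in $B_{(1-\eta)R}$ with $|\nabla\chi|\le C/(\eta R)$. Note that $\||u||\nabla\chi|\|_2\le C_\eta\|u\|_6$. Hence \eqref{renorm} gives, for admissible $b$,
\begin{align}\label{transport}
\Big|\frac d{dt}\int\chi b\,dx\Big|\le C_\eta\|b\|_2\|u\|_*.
\end{align}

Let $\Gamma$ be the Newtonian kernel multiplied by a standard cutoff function supported in $B_\eta$. Then $\Delta\Gamma*f=f-\omega*f$, where $\omega\in C_c^\infty(B_\eta)$ and $|\omega|\le C_\eta$.

\begin{lemma}\label{flux}
Let $b$ be admissible with $b\le C(1+\rho^{\gamma/3})$. Put $W=\nabla\Gamma*(\chi b)$ and
\begin{align*}
I=\int\rho\tilde u\cdot W\,dx,\qquad J=\int\rho\tilde u\cdot(\partial_tW+u\cdot\nabla W)\,dx.
\end{align*}
Then, in the sense of distributions in time,
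\begin{align}\label{fluxid}
\int\chi(P-\nu\divg u)b\,dx=I'-J+\int(P-\nu\divg u)\,\omega*(\chi b)\,dx.
\end{align}
If $3/2<a<6$ and $1/q=2/3-1/a$, then, with constants that also depend on $a$,
\begin{align}
|I|&\le C_\eta\|\rho\|_{L^a+L^{2\gamma}}(\|u\|_*+|m|)\,\|b\|_{L^1\cap L^{2q/(q+2)}},\label{Ibound}\\
|J|&\le C_\eta\|\rho\|_{L^a+L^{2\gamma}}(\|u\|_*+|m|)\,\|u\|_*\|b\|_{L^{6/5}\cap L^q}.\label{Jbound}
\end{align}
\end{lemma}
\begin{proof}
Suppose first that $b$ is bounded. After mollification, we can test the momentum equation with $W$. Since $W$ is a gradient, $\int\bS(u):\nabla W=\nu\int\divg u\divg W$, and \eqref{fluxid} follows. By \eqref{renorm},
\begin{align*}
Z\vcentcolon=\partial_tW+u\cdot\nabla W=u\cdot\nabla W-\nabla\Gamma*\divg(\chi bu)+\nabla\Gamma*f,
\end{align*}
where $|f|\le Cb(|\nabla u|+|u||\nabla\chi|)$. Let $1/s_*=5/6-1/a=1/6+1/q$, so that $q>2$ and $3/2<s_*<6$. The Calder\'on-Zygmund, Young and Hardy-Littlewood-Sobolev inequalities give, for $1<s\le s_*$,
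\begin{align*}
\|W\|_s\le C\|b\|_{L^1\cap L^{2q/(q+2)}},\qquad\|Z\|_s\le C_\eta\|u\|_*\|b\|_{L^{6/5}\cap L^q}.
\end{align*}
Here we use $\|f\|_1\le C_\eta\|b\|_2\|u\|_*$ when $s<3/2$. The four exponents dual to those of $\rho u$ and $\rho m$ lie in $(1,s_*]$. So \eqref{Ibound} and \eqref{Jbound} follow from H\"older's inequality.

Taking $b=\min(P^{1/3},j)$ and $a=q=3$, and letting $j\to\infty$, we find $P\in L^{4/3}_{loc}$. The case of unbounded $b$ then follows by the same truncation.
\end{proof}

\begin{lemma}\label{relative}
Let $(\rho,u,m)$ satisfy also \eqref{LEIframe}, and let $\phi\in C_c^\infty(B_R)$. For a.e. $t_1$, the following holds. Let $K\ge1$ and $v\in L^\infty(H^1)\cap L^2(W^{1,6})\cap H^1(L^2)$ on $(t_1,t_2)\times B_R$. Put
\begin{align*}
g=\tilde u-v,\qquad\mathcal R=\rho(\partial_tv+u\cdot\nabla v)-\cL v+\nabla P_K.
\end{align*}
Then, for a.e. $t\in(t_1,t_2)$,
\begin{align}\label{REI}
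\Big[\int\phi^2&\Big(\frac12\rho|g|^2+H^K\Big)dx\Big]_{t_1}^t+\mu\int_{t_1}^t\!\int\phi^2|\nabla g|^2\le-\int_{t_1}^t\!\int\phi^2\big(\mathcal R\cdot g+P^K\divg v\big)\nonumber\\
&+\int_{t_1}^t\!\int\Big(\Big(\frac12\rho|g|^2+H^K\Big)u+P^Kg-\bS(g)g\Big)\cdot\nabla\phi^2.
\end{align}
\end{lemma}
\begin{proof}
Test \eqref{LEIframe} with $\phi^2$ between two Lebesgue points $t_1$ and $t$. Add the momentum equation tested with $-\phi^2v$ and the continuity equation tested with $\phi^2|v|^2/2$. Then subtract \eqref{renorm}, tested with $\phi^2$, for $b=P/(\gamma-1)-H^K$. This function grows linearly and satisfies $\rho b'-b=P_K$. Rearranging gives \eqref{REI}.

The use of $v$ as a test function is justified by mollification. Indeed, $\rho\tilde u\in L^2(L^2)$, while $\rho\tilde u\otimes u$ and $P$ belong to $L^2(L^{6/5})$.
\end{proof}

\subsection{Lam\'e system with rough coefficients}
In the next lemma, it is essential that the constants do not depend on the bounds of $\varrho$. We fix
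\begin{align}\label{pdef}
\frac1p\vcentcolon=\frac16+\frac1{4\gamma},\qquad\text{so that}\qquad1-\frac4p=\frac13-\frac1\gamma>0.
\end{align}

\begin{lemma}\label{lame}
Let $\varrho$ be measurable on $(t_1,t_2)\times\R^3$, bounded from above and below by positive constants, and equal to $1$ for $x$ outside a ball $B$. Let $z_1\in\dot H^1(\R^3)$ and $F\in L^2(L^2)$, and put $Y=\|\nabla z_1\|_2+\|\sqrt\varrho F\|_{L^2(L^2)}$. Then there is a solution to
\begin{align*}
\varrho\,\partial_tz-\cL z=\varrho F,\qquad z(t_1)=z_1,
\end{align*}
such that
\begin{gather*}
\|\nabla z\|_{L^\infty(L^2)}+\|\sqrt\varrho\,\partial_tz\|_{L^2(L^2)}\le CY,\qquad\|\nabla z\|_{L^2(L^6)}\le C\|\varrho\|_\infty^{1/2}Y,\\
\|\nabla z\|_{L^2(L^p(B))}\le C_B\big(1+\|\varrho\|_{L^\infty(L^{2\gamma}(B))}^{1/2}\big)Y.
\end{gather*}
\end{lemma}
\begin{proof}
Use a Galerkin approximation in $\dot H^1$ and test with $\partial_tz$. No derivative of $\varrho$ appears, and the first bound follows. Next, write $\cL z=\sqrt\varrho\cdot\sqrt\varrho(\partial_tz-F)$. The operator $\nabla\cL^{-1}$ maps $L^2$ into $L^6$, and $L^s$ into $L^p$ when $1/s=1/2+1/(4\gamma)$. This gives the other two bounds.
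\end{proof}

\section{Approximation by solutions to the Lam\'e system}\label{approx}

In this section and the next, we work under the following
\begin{assumption}\label{small}
$(\rho,u,m)$ is a suitable solution to \eqref{frame} in $(-1,1)\times B_R$ with $R\ge2$. For some $\eps\in(0,1]$,
\begin{align*}
\rho\ge\frac1{\eps R^2}\qquad\text{and}\qquad\int_{-1}^1\Big(\|u\|_*^2+|m|^2+\int_{B_R}PP_1\,dx\Big)dt\le\eps.
\end{align*}
\end{assumption}

All constants below are independent of $R$.

\begin{theorem}\label{approximation}
Under Assumption \ref{small}, let $K=\eps^{-\kappa}$ with $\kappa=1/18$, and let $0<\eta\le1/2$. There exist a vector $m_1$ and a function $h(t)\ge0$, with $|m_1|^2\le C_\eta\eps$ and $\int h\,dt\le C_\eta\eps K^{-2}$, such that
\begin{align}\label{approxbounds}
\|\tilde u-m_1\|_*^2+\|P_K\|_2^2\le C_\eta\eps+h(t),\qquad\int_{\{P>2K\}}P\,dx\le C_\eta\eps K^{-2}
\end{align}
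on $B_{(1-\eta)R}$, for a.e. $|t|<1-\eta$. If $m=0$, then $m_1=0$.
\end{theorem}
\begin{proof}
For now, let $K\ge1$ be arbitrary and let $1/2\le s<s+\eta<1$. Define
\begin{align*}
\mathsf E(s)=\esssup_{|t|<s}\int_{B_{sR}}PP_1\,dx,\qquad E=\mathsf E(s+\eta),\qquad\pi(t)=\int_{B_{(s+\eta)R}}PP_1\,dx.
\end{align*}
We work in the cylinder $|t|<s+\eta$, $|x|<(s+\eta)R$. There $\pi\le E<\infty$ and $\int\pi\,dt\le\eps$. We do not yet know that $E$ is small. With $\rho_h=\rho1_{\{\rho>1\}}$, we have
\begin{align}\label{rhoh}
\|\rho_h\|_q\le E^{1/q}\quad(1\le q\le3),\qquad\|\rho\|_{L^3+L^{2\gamma}}\le C(1+E^{1/3}).
\end{align}
Let $B'=B_{(s+\eta/2)R}$ and $Q'=(-s-\eta/2,s+\eta/2)\times B'$.

\medskip\noindent{\it Step 1. The pressure.}
Take
\begin{align*}
b=\min(P^2,K^{5/3}P^{1/3}),\qquad\hat b=\rho\int_0^\rho b(r)r^{-2}\,dr.
\end{align*}
Since $\gamma/3\le\rho b'/b\le2\gamma$, the function $\hat b$ is comparable to $b$. Moreover, $\rho\hat b'-\hat b=b$ and $\|b\|_q\le K^2\pi^{1/q}$ for $1\le q\le3$.

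Apply Lemma \ref{flux} on $B_{(s+\eta)R}$, with $a=q=3$, with $\eta/4$ in place of $\eta$, and with $\chi=1$ on $B'$. Adding \eqref{renorm} for $\hat b$, we get
\begin{align}\label{damped}
\frac d{dt}\Big(\nu\int\chi\hat b\,dx-I\Big)+\int\chi Pb\,dx=\mathcal J,
\end{align}
where $\mathcal J=\nu\int\hat bu\cdot\nabla\chi+\int(P-\nu\divg u)\,\omega*(\chi b)-J$. We have
\begin{align*}
|I|&\le C_\eta K^2(1+E^{1/3})(\|u\|_*+|m|)(\pi+\pi^{5/6}),\\
|J|&\le C_\eta K^2(1+E^{1/3})(\|u\|_*+|m|)\|u\|_*(E^{5/6}+E^{1/3}),\\
|\mathcal J+J|&\le C_\eta K^2\big(\pi^{5/6}\|u\|_*+(\pi^{1/2}+\pi+\|u\|_*)\pi\big).
\end{align*}
Therefore,
\begin{align}\label{Omega}
\int(|I|+|\mathcal J|)\,dt\le C_\eta\Omega,\qquad\Omega\vcentcolon=K^2\eps(E^{1/3}+E^{7/6}).
\end{align}

Multiply \eqref{damped} by $\zeta^2$, where $\zeta(t)$ is a cutoff function equal to $1$ for $|t|<s+\eta/2$. Distinguishing whether or not $\zeta P$ exceeds a large multiple of $|\zeta'|$, we find
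\begin{align*}
2\nu\zeta|\zeta'|\hat b\le\frac12\zeta^2Pb+C_\eta PP_1.
\end{align*}
Integrating in time, we obtain for a.e. $|t|<s+\eta/2$ that
\begin{align}\label{pressurebounds}
\iint_{Q'}Pb\le C_\eta(\eps+\Omega),\qquad\int_{B'}b(t)\,dx\le C_\eta(\eps+\Omega+|I(t)|).
\end{align}
Note that $b\ge P_K^2$, and that $Pb\ge P^{4/3}$ where $P\ge1$. So \eqref{interp} gives
\begin{align}\label{highpressure}
\|P^K\|_{L^2(L^{6/5}(B'))}^2\le C_\eta K^2\eps E^{2/3}(1+E^{7/6}).
\end{align}

\medskip\noindent{\it Step 2. The comparison field.}
Put $\Pi=\eps+\iint_{Q'}PP_K^2$. Then $\Pi\le2K^2\eps$. Choose $t_1\in(-s-\eta/2,-s)$ at which Lemma \ref{relative} applies and
\begin{align*}
\|u\|_*^2+|m|^2\le C_\eta\eps,\qquad\int_{B'}(P_K^2+K^2H^K)\,dx\le C_\eta\Pi.
\end{align*}
Set $m_1=m(t_1)$. Now let $\chi$ be a cutoff function supported in $B'$ and equal to $1$ on $B_{(s+\eta/4)R}$. Let $\phi$ be one supported in $B_{(s+\eta/4)R}$ and equal to $1$ on $B_{sR}$.

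Let $\varrho=\min(\rho,K^{1/\gamma})$ on $B'$ and $\varrho=1$ elsewhere. Define $y$ and, by Lemma \ref{lame}, $z$ through
\begin{align*}
y=\nu^{-1}\nabla\Delta^{-1}(\chi P_K),\qquad\varrho\,\partial_tz=\cL z,\qquad z(t_1)=\chi u(t_1)-y(t_1).
\end{align*}
Then $\cL y=\nabla(\chi P_K)$ and
\begin{align}\label{zbounds}
\|\nabla z\|_{L^\infty(L^2)}^2+\|\sqrt\varrho\,\partial_tz\|_{L^2(L^2)}^2+K^{-1}\|\nabla z\|_{L^2(L^6)}^2\le C_\eta\Pi.
\end{align}
By \eqref{renorm}, the field $\dot y=\partial_ty+u\cdot\nabla y$ satisfies
\begin{align}\label{ydot}
\dot y=u\cdot\nabla y-\nu^{-1}\nabla\Delta^{-1}\big(\divg(\chi P_Ku)-f\big),\qquad|f|\le CP_K(\chi|\nabla u|+|u||\nabla\chi|).
\end{align}
Thus $\|\dot y\|_2\le C_\eta\|P_K\|_3\|u\|_*$ and $\|\dot y\|_3\le C_\eta\|P_K\|_6\|u\|_*$. Since $\|P_K\|_q\le KE^{1/q}$ for $q\ge2$, it follows from \eqref{rhoh} that
\begin{align}\label{ydotbound}
\|\sqrt\rho\,\dot y\|_2\le\|\dot y\|_2+E^{1/6}\|\dot y\|_3\le C_\eta KE^{1/3}\|u\|_*.
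\end{align}

We take $v=y+z+m_1$ in Lemma \ref{relative}. On $\supp\phi$, we have $g(t_1)=0$ and
\begin{align*}
\mathcal R=\rho(\dot y+u\cdot\nabla z)+(\rho-\varrho)\partial_tz,\qquad\divg v=\nu^{-1}P_K+\divg z.
\end{align*}
Write $g=g_0+n$ with $g_0=u-y-z$ and $n=m-m_1$. Then
\begin{align*}
\int(\|g_0\|_*^2+|n|^2)\,dt\le C_\eta K^2\eps.
\end{align*}

\medskip\noindent{\it Step 3. The error.}
Let $\mathsf X=\esssup_{t_1<t<s}\|\phi\sqrt\rho\,g\|_2$. We estimate the right side of \eqref{REI} term by term. By \eqref{ydotbound} and $\|\sqrt\rho\,u\cdot\nabla z\|_2\le\|u\|_6(\|\nabla z\|_3+E^{1/6}\|\nabla z\|_6)$,
\begin{align*}
\iint\phi^2\rho|\dot y+u\cdot\nabla z||g|\le C_\eta K^2\mathsf X\big(\eps^{1/2}E^{1/3}+\eps+\eps E^{1/6}\big).
\end{align*}
Where $\rho\ne\varrho$, we have $\varrho\ge1$ and $0\le\rho-\varrho\le\rho_h$. So
\begin{align*}
\iint\phi^2(\rho-\varrho)|\partial_tz||g|&\le\int\|\sqrt\varrho\,\partial_tz\|_2\big(E^{1/3}\|g_0\|_6+E^{1/2}|n|\big)dt\\
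&\le C_\eta K^2\eps(E^{1/3}+E^{1/2}).
\end{align*}
The contribution $-\nu^{-1}\phi^2P^KP_K$ has a good sign and is dropped. By \eqref{highpressure}, the other terms containing $P^K$ or $H^K$ are at most
\begin{align*}
C_\eta\int\Big(\|P^K\|_{6/5}\big(\|\nabla z\|_6+\|u\|_6+\|g_0\|_6\big)+\pi|n|\Big)dt\le C_\eta K^3\eps(E^{1/3}+E^{11/12}).
\end{align*}
Next, $\|\rho\|_3^{1/2}\le CR^{1/2}+E^{1/6}$ and $\|\rho\|_{3/2}^{1/2}\le CR+E^{1/3}$. Hence
\begin{align*}
\iint\rho|g|^2|u|\phi|\nabla\phi|&\le\frac{C_\eta\mathsf X}R\int\big(\|\rho\|_3^{1/2}\|g_0\|_6+\|\rho\|_{3/2}^{1/2}|n|\big)\|u\|_6\,dt\\
&\le C_\eta K\mathsf X\eps(1+E^{1/3}).
\end{align*}
Finally, the lower bound on the density says that $R^{-1}\le(\eps\rho)^{1/2}$. Thus
\begin{align*}
\iint|\nabla g||g|\phi|\nabla\phi|\le C_\eta\eps^{1/2}\mathsf X\|\nabla g\|_{L^2(L^2)}\le C_\eta K\mathsf X\eps.
\end{align*}
By Young's inequality, we arrive at
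\begin{align}\label{error}
\mathsf X^2+\esssup_t\int\phi^2H^K+\iint\phi^2|\nabla g|^2\le C_\eta\Big(\frac\Pi{K^2}+K^4\eps\big(\eps+E^{1/3}+E^{11/12}\big)\Big).
\end{align}

\medskip\noindent{\it Step 4. Conclusion.}
First take $K=1$. By \eqref{transport}, $\esssup_t\int\phi^2P_1^2\le C_\eta\eps$. Since $PP_1\le C(P_1^2+H^1)$, \eqref{error} gives
\begin{align*}
\mathsf E(s)\le C\eta^{-N}\eps\big(1+\mathsf E(s+\eta)\big)^{11/12}.
\end{align*}
Iterating with the gaps $2^{-j}\eta$ shows that $\mathsf E(s)\le C(1-s)^{-12N}$. Inserting this bound on the right, we get $\mathsf E(1-\eta)\le C_\eta\eps$.

Now take $K=\eps^{-1/18}$, $s=1-\eta$ and the gap $\eta/2$. Then $E\le C_\eta\eps$. So $\Omega\le C_\eta\eps K^{-2}$, and $\Pi\le C_\eta\eps$ by \eqref{pressurebounds}. The right side of \eqref{error} is therefore at most $C_\eta\eps K^{-2}$. This proves the second bound in \eqref{approxbounds}.

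On $B_{sR}$, we have $\|g\|_6\le C(\|\nabla g\|_2+R^{-1}\|g\|_2)\le C(\|\nabla g\|_2+\mathsf X)$. We also have $\|y\|_*^2\le C\int_{B'}b\,dx$. In view of \eqref{Omega}, \eqref{pressurebounds} and \eqref{zbounds}, the first bound in \eqref{approxbounds} holds with $h=C_\eta(\|g\|_*^2+|I|)$.
\end{proof}

The gain $K^{-2}$ in Theorem \ref{approximation} allows us to iterate.

\begin{theorem}\label{iteration}
There exists $\eps_0\in(0,1)$ with the following property. If Assumption \ref{small} holds with $\eps=\eps_0$, then, in some inertial frame and on some cylinder around the origin,
\begin{align}\label{subcritical}
u\in L^q(H^1)\quad\text{for all }q<\infty,\qquad P\in L^\infty(L^2).
\end{align}
\end{theorem}
\begin{proof}
Note that $PP_K\le2P_K^2+KP1_{\{P>2K\}}$. So \eqref{approxbounds} gives, on $B_{(1-\eta)R}$,
\begin{align}\label{decay}
\theta^{-\sigma}\int_{|t-t_*|<\theta}\Big(\|\tilde u-m_1\|_*^2+\int PP_{1/\theta}\,dx\Big)dt\le C_\eta\theta^{1-\sigma}\eps
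\end{align}
whenever $\eps^\kappa\le\theta\le1/4$ and $|t_*|\le1/4$.

Apply this with $\eps=\eps_0$ and $\eta=1/2$. Pass to the inertial frame in which the velocity is $\tilde u-m_1$, and which agrees with the moving frame at $t=0$. The two frames differ by at most $\int|m-m_1|\,dt\le C\eps_0^{1/2}\le R/4$. From now on, $u$ denotes the velocity in the inertial frame. For $|t_*|\le1/4$, put
\begin{align*}
\mathcal E(\tau,r)=\tau^{-\sigma}\int_{|t-t_*|<\tau}\Big(\|u\|_*^2+\int PP_{1/\tau}\,dx\Big)dt,
\end{align*}
with norms on $B_r$. Then $\mathcal E(\tau_1,r_1)\le\eps_1$, where $\tau_1=\eps_0^\kappa$, $r_1=R/4$ and $\eps_1=C\tau_1^{1-\sigma}\eps_0$. Define
\begin{align*}
\tau_{k+1}=\eps_k^\kappa\tau_k,\qquad r_{k+1}=(1-2^{-k-1})r_k,\qquad\eps_{k+1}=C2^{Nk}\eps_k^{1+\kappa(1-\sigma)},
\end{align*}
with $C\ge1$. Since $\sigma<1$, for small $\eps_0$ we have $\eps_k\le\eps_0^{\Lambda^k}$ with some $\Lambda>1$. Moreover,
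\begin{align*}
r_k\ge R/8,\qquad\eps_0\tau_k^{1-\sigma}\le\eps_k\le e^{Ck^2}\tau_k^{1-\sigma}.
\end{align*}
In particular, for small $\eps_0$,
\begin{align*}
\frac{\rho r_k^2}{\tau_k}\ge\frac1{64\eps_0\tau_k}\ge\frac1{\eps_k},\qquad r_k\tau_k^{-(\gamma+1)/(2\gamma)}\ge2.
\end{align*}
So if $\mathcal E(\tau_k,r_k)\le\eps_k$, the solution rescaled by \eqref{scaling} about $t_*$ satisfies Assumption \ref{small} with $m=0$ and $\eps=\eps_k$. Then \eqref{decay} gives $\mathcal E(\tau_{k+1},r_{k+1})\le\eps_{k+1}$. By induction, this holds for all $k$.

For $\tau_{k+1}\le\tau\le\tau_k/4$, \eqref{decay} also gives $\mathcal E(\tau,R/8)\le e^{Ck^2}\tau^{1-\sigma}$. The same bound is immediate for $\tau_k/4\le\tau\le\tau_k$. As $\log(1/\tau_k)$ grows exponentially in $k$, we conclude that for every $\delta>0$,
\begin{align*}
\mathcal E(\tau,R/8)\le\tau^{1-\sigma-\delta}
\end{align*}
for all small $\tau$, uniformly in $|t_*|\le1/4$.

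Let $\kappa'=\kappa(1-\sigma)/2$ and $\delta<\kappa'/2$. Apply Theorem \ref{approximation} once more at scale $\tau$, with $\eps=\tau^{1-\sigma-\delta}$ and $\eta=1/2$. Then $K\ge\tau^{-\kappa'}$. Undoing the scaling, we get on $B_{R/16}$, for $|t-t_*|<\tau/2$,
\begin{align*}
\|u\|_*^2\le C\tau^{-\delta}+h(t),\qquad\int h\,dt\le C\tau^{1+\kappa'},\qquad\int_{\{P>2K/\tau\}}P\,dx\le C\frac\tau K\,\tau^{\kappa'/2}.
\end{align*}
Cover $(-1/4,1/4)$ by $O(1/\tau)$ such intervals. The set of times at which $\|u\|_*^2>2C\tau^{-\delta}$ has measure at most $C\tau^{\kappa'}$. Since $\delta$ is arbitrarily small, $u\in L^q(H^1)$ for all finite $q$.

Finally, $K/\tau$ is a power of $1/\tau$. So the last bound says that $\int_{\{P>L\}}P\,dx\le CL^{-1-\delta'}$ for some $\delta'>0$ and all large $L$. Hence $P\in L^\infty(L^2)$.
\end{proof}

\section{An $\eps$-regularity theorem}\label{epsreg}

Our aim in this section is to establish
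\begin{theorem}\label{onescale}
If Assumption \ref{small} holds with $\eps=\eps_0$, then the origin is a regular point.
\end{theorem}

The proof takes three lemmas. In all of them, $(\rho,u)$ is a suitable weak solution in a cylinder $\mathcal Q$, on which $\rho$ has a positive lower bound and \eqref{subcritical} holds. Constants may now depend on the solution.

\begin{lemma}\label{Lthree}
We have $\nabla u,P\in L^q_{loc}(\mathcal Q)$ for some $q>3$.
\end{lemma}
\begin{proof}
Let $\delta_0=\min(1-4/p,1/6)$, with $p$ as in \eqref{pdef}. Suppose that $\nabla u,P\in L^q_{loc}$ for some $q\in[2,3]$, which is true for $q=2$. It suffices to show that they belong to $L^{q'}_{loc}$ for every $q'<q+\delta_0$.

Fix a cylinder compactly contained in $\mathcal Q$, with base $B$. Fix cutoff functions $\chi,\chi_0\in C_c^\infty(B)$ with $\chi_0=1$ on $\supp\chi$, and put $\hat u=\chi_0u$. Let $\eps>0$ be small, let $K$ be large, and put $\tau=K^{-\eps}$. We write $A_1\lessapprox A_2$ if $A_1\le C_\eps K^{C\eps}A_2$. By \eqref{subcritical}, the set $\mathcal B$ of times at which $\|u\|_*>K^\eps$ satisfies
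\begin{align}\label{badtimes}
\int_{\mathcal B}\|u\|_*^2\,dt\le C_\eps K^{-10}.
\end{align}
Take any interval of length $\tau$. Extend it to the left, by at most $\tau$, to an interval $(t_1,t_2)$ with $\|u(t_1)\|_*+\|P(t_1)\|_q\lessapprox1$.

\medskip\noindent{\it The comparison field.}
Let $y=\nu^{-1}\nabla\Delta^{-1}(\chi P_K)$ and $\dot y=\chi_0(\partial_ty+u\cdot\nabla y)$. Put $q_1=4q/(q+2)$ and $q_2=2q/(q-1)$. Then $q_1<3$, $q_2\ge q$ and $1/q_1+1/q_2=3/4$. By \eqref{ydot}, Sobolev's inequality and interpolation,
\begin{align*}
\|\dot y\|_{12/5}^2\le C\|\nabla\hat u\|_{q_1}^2\|P_K\|_{q_2}^2\le CK^{3-q}\|u\|_*\|\nabla\hat u\|_q\|P\|_q^{q-1}.
\end{align*}
We use this bound off $\mathcal B$, and its version with $q=2$ on $\mathcal B$. Since $\rho\in L^\infty(L^6)$, we obtain
\begin{align*}
\|\sqrt\rho\,\dot y\|_{L^2(L^2)}^2\lessapprox K^{3-q}.
\end{align*}

Let $\varrho=\min(\rho,K^{10})$ on $B$ and $\varrho=1$ elsewhere. We solve
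\begin{align*}
\varrho(\partial_tz+\hat u\cdot\nabla z+\dot y)=\cL z,\qquad z(t_1)=\chi u(t_1)-y(t_1).
\end{align*}
Since $p>4$, there is $\vartheta\in(0,1)$ with
\begin{align*}
\|\sqrt\varrho\,\hat u\cdot\nabla z\|_2\le C\|u\|_6\|\nabla z\|_{L^4(B)}\le C\|u\|_6\|\nabla z\|_2^\vartheta\|\nabla z\|_{L^p(B)}^{1-\vartheta}.
\end{align*}
The norm of $u$ in $L^{2/\vartheta}((t_1,t_2);L^6)$ is small for large $K$. So Lemma \ref{lame} and a Neumann series give a solution with
\begin{align}\label{zthree}
\|\nabla z\|_{L^\infty(L^2)}^2+\|\nabla z\|_{L^2(L^p(B))}^2+\|\sqrt\varrho\,\partial_tz\|_{L^2(L^2)}^2\lessapprox K^{3-q}.
\end{align}

\medskip\noindent{\it The error.}
Apply Lemma \ref{relative} with $v=y+z$ and with $\phi$ supported in $\{\chi=1\}$. There $g(t_1)=0$, and $\|u\|_{L^2(L^6)}^2+\|g\|_{L^2(L^6)}^2\lessapprox K^{3-q}$. The initial term is
\begin{align*}
\int\phi^2H^K(t_1)\,dx\lessapprox K^{1-q}.
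\end{align*}
The residual is $\mathcal R=(\rho-\varrho)(\partial_tz+u\cdot\nabla z+\dot y)$, and $\|(\rho-\varrho)/\sqrt\varrho\|_3\le CK^{-5}$. So it contributes $\lessapprox K^{-2-q}$. Next,
\begin{align*}
-P^K\divg v=-P^K\Big(\frac K\nu+\divg z\Big)\le-\frac K{2\nu}P^K+\frac CKP^K|\nabla z|^2.
\end{align*}
As $P\in L^\infty(L^2)$, we have $\|P^K\|_{p/(p-2)}\le CK^{4/p-1}$. By \eqref{zthree}, the last term contributes $\lessapprox K^{1-q+4/p}$.

By \eqref{interp}, $\|P^K\|_{L^2(L^{6/5})}^2\le CK^{-2/3}K^{4/3-q}$. So the fluxes containing $P^K$ or $H^K$ contribute $\lessapprox K^{11/6-q}$. All the contributions so far are $\lessapprox K^{2-q-\delta_0}$.

To remove the other two fluxes, we use cutoff functions $\phi_0,\phi_1,\dots$, each equal to $1$ on a ball containing the support of the next. Put
\begin{align*}
e_i=\esssup_t\int\phi_i^2\rho|g|^2+\iint\phi_i^2(|\nabla g|^2+KP^K).
\end{align*}
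On the ball where $\phi_i=1$, the lower bound on $\rho$ gives $\|g\|_{L^2(L^2)}^2\le C\tau e_i$ and $\|g\|_{L^2(L^6)}^2\le Ce_i$. On this ball, therefore,
\begin{align*}
\iint\big(|\nabla g||g|+\rho|g|^2|u|\big)\le C\tau^{1/2}e_i+Ce_i\|u\|_{L^2((t_1,t_2);L^6)}\le C\tau^{1/4}e_i.
\end{align*}
It follows that
\begin{align*}
e_{i+1}\le C_\eps\tau^{1/4}e_i+C_\eps K^{2-q-\delta_0+C\eps}.
\end{align*}
Also $e_0\lessapprox K$. After $\lceil12/\eps\rceil$ steps, we get $e_i\lessapprox K^{2-q-\delta_0}$.

\medskip\noindent{\it Conclusion.}
Sum over the $O(K^\eps)$ intervals. On a smaller cylinder, $|\{P>2K\}|\lessapprox K^{-q-\delta_0}$. Since $\eps$ and the cylinders are arbitrary, $P\in L^{q'}_{loc}$ for all $q'<q+\delta_0$.

Now write $\nabla u=\nabla g+\nabla y+\nabla z$ on each interval. We have
\begin{align*}
|\{|\nabla g|>K/3\}|\lessapprox K^{-q-\delta_0},\qquad|\{|\nabla y|>K/3\}|\le CK^{-4}\iint\chi P_K^4\le CK^{-q'}.
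\end{align*}
For $t\notin\mathcal B$, the set $S_t=\{x\in B:|\nabla u|>K,\ |\nabla z|>K/3\}$ satisfies $|S_t|\lessapprox K^{-2}$. Hence
\begin{align*}
|S_t|\le9K^{-2}\|\nabla z\|_p^2|S_t|^{1-2/p}\lessapprox K^{-4+4/p}\|\nabla z\|_p^2.
\end{align*}
By \eqref{zthree} and \eqref{badtimes}, $\int|S_t|\,dt\lessapprox K^{-q-\delta_0}$. Thus $|\{|\nabla u|>K\}|\lessapprox K^{-q'}$, and the proof is complete.
\end{proof}

\begin{lemma}\label{bounded}
We have $\rho\in L^\infty_{loc}(\mathcal Q)$.
\end{lemma}
\begin{proof}
All statements in this proof are local, and the support of $\Gamma$ is taken as small as needed. By Lemma \ref{Lthree}, $u\in L^3(C^\alpha)$ for some $\alpha>0$. Let $\psi=\partial_j\Gamma*(\rho u_j)$. The momentum equation gives
\begin{align}\label{psi}
\partial_t\psi+u\cdot\nabla\psi=\nu\divg u-P+F,
\end{align}
where
\begin{align*}
F=u_i\,\partial_i\partial_j\Gamma*(\rho u_j)-\partial_i\partial_j\Gamma*(\rho u_iu_j)-\omega*(\nu\divg u-P).
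\end{align*}
The first two terms form a commutator. So there is $f\in L^{3/2}(dt)$ such that
\begin{align}\label{Fbound}
|F(t,x)|\le f(t)\Big(1+\int_{\supp\Gamma}|x'|^{\alpha-3}\rho(t,x-x')\,dx'\Big).
\end{align}

We claim that $\psi$ is bounded. By \eqref{subcritical}, $\rho u\in L^r(L^{s})$ for all finite $r$, where $1/s=1/6+1/(2\gamma)<1/3$. So $\psi\in L^r(C^{\alpha'})$, with $\alpha'>0$ independent of $r$. The spatial mollifications $\psi_h$ of $\psi$ satisfy
\begin{align*}
\|\psi_h-\psi_{2h}\|_{L^r(L^\infty)}\le Ch^{\alpha'},\qquad\|\psi_h\|_{H^1(L^\infty)}\le Ch^{-N}.
\end{align*}
The Gagliardo-Nirenberg inequality in time gives $\|\psi_h-\psi_{2h}\|_\infty\le Ch^{(\alpha'r-2N)/(r+2)}$. For large $r$, this is summable over dyadic $h$. The claim follows.

Let $\Theta=\rho e^{\psi/\nu}$, which is comparable to $\rho$. Mollify $\rho$ as in \cite{DL} and use \eqref{psi}. For smooth $\beta$ that is constant for large arguments, we get
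\begin{align}\label{Theta}
\partial_t(\rho\beta(\Theta))+\divg(\rho\beta(\Theta)u)=\nu^{-1}\rho\Theta\beta'(\Theta)(F-P).
\end{align}

Suppose that $\rho\in L^\infty(L^k)\cap L^{k+\gamma}(L^{k+\gamma})$, which is true for $k=2\gamma$. Put $n=k+\gamma/3-1$. Then
\begin{align*}
\|\rho\|_{n+1}^{n+1}\le\|\rho\|_k^{2k/3}\|\rho\|_{k+\gamma}^{(k+\gamma)/3}\in L^3(dt).
\end{align*}
So $\rho^n(1+|u|+|F|)$ is integrable by \eqref{Fbound}. In \eqref{Theta}, take nondecreasing truncations $\beta$ of $\Theta^{n-1}$, and use a cutoff function in space and time. This gives $\rho\in L^\infty(L^n)\cap L^{n+\gamma}(L^{n+\gamma})$. Since $\gamma>3$, finitely many such steps lead to $k>3/\alpha$. Then $F\in L^1(L^\infty)$ by \eqref{Fbound}.

Fix a point $(t_0,x_0)$ and $t_1<t_0$. Define
\begin{align*}
\Lambda(t)=\frac1\gamma\log\frac{C_1}{t-t_1}+\frac1\nu\int_{t_1}^t\|F\|_\infty\,dt'.
\end{align*}
If $C_1$ is large, then $\nu^{-1}(F-P)\le\Lambda'$ wherever $\log\Theta>\Lambda$. Let $\beta_0$ be smooth and nondecreasing, with $\{\beta_0>0\}=(0,\infty)$ and $\beta_0=1$ on $[1,\infty)$. As in \eqref{Theta}, the function $w=\rho\beta_0(\log\Theta-\Lambda)$ satisfies $\partial_tw+\divg(wu)\le0$. Moreover, $\int w\,dx\to0$ as $t\downarrow t_1$.

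Test this inequality with $\chi(|x-x_0|+\int_{t_1}^t\|u\|_\infty\,dt')$, where $\chi$ is a nonincreasing cutoff function. The flux term has a good sign. If $t_1$ is close to $t_0$, we conclude that $w=0$ near $(t_0,x_0)$. Hence $\rho$ is bounded there.
\end{proof}

\begin{lemma}\label{holder}
We have $u\in C^{\alpha/2,\alpha}_{loc}(\mathcal Q)$ for every $\alpha<1$.
\end{lemma}
\begin{proof}
We may assume that $\rho$ is bounded from above and below, and that $u\in L^3(L^\infty)$. Consider first a solution to
\begin{align}\label{frozen}
\rho_\infty(x)\,\partial_tv=\cL v\quad\text{in }(-1/4,1/4)\times B_{1/2},
\end{align}
where $\rho_\infty$ has the same bounds as $\rho$. This is the system studied in \cite{Xu}. All time derivatives of $v$ solve \eqref{frozen}, so they are controlled in $L^\infty(H^1)$ by interior energy estimates. By elliptic regularity, $v$ and $\partial_tv$ are then controlled in $L^\infty(W^{2,6})$. Thus $v$ is Lipschitz near the origin, with a constant controlled by its $L^2$-norm.

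Let $\Phi(r)$ be the root mean square oscillation of $u$ over a parabolic cylinder of radius $r$. We claim that there are $\theta\in(0,1/4)$ and $C_1,r_1>0$ such that
\begin{align}\label{campanato}
\Phi(\theta r)\le\theta^\alpha\Phi(r)+C_1r
\end{align}
for all centers and all $r<r_1$. The lemma then follows from Campanato's criterion.

If \eqref{campanato} fails for a given $\theta$, it fails along cylinders with $r_n\to0$ and $\Phi(r_n)/r_n\to\infty$. Rescale them parabolically to unit size. Let $u_n$ be the velocity minus its mean, divided by $\Phi(r_n)$. Then
\begin{align*}
\partial_t\rho_n+\divg(\rho_nw_n)=0,\qquad\partial_t(\rho_nu_n)+\partial_j(\rho_nu_nw_{n,j})-\cL u_n+\nabla P_n=0,
\end{align*}
where $w_n\to0$ in $L^2(L^\infty)$ and $\|P_n\|_\infty\le Cr_n/\Phi(r_n)\to0$.

Lemma \ref{relative}, with $v$ constant and $K>\|P\|_\infty$, bounds $u_n$ locally in $L^\infty(L^2)\cap L^2(H^1)$. By the equations, $\rho_n$ and $\rho_nu_n$ are locally compact in $C(H^{-1})$. Along a subsequence, therefore,
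\begin{align*}
\rho_n\rightharpoonup\rho_\infty(x),\qquad u_n\rightharpoonup v,\qquad\rho_nu_n\rightharpoonup\rho_\infty v,\qquad\rho_n|u_n|^2\rightharpoonup\rho_\infty|v|^2.
\end{align*}
It follows that $u_n\to v$ in $L^2_{loc}$ and that $v$ solves \eqref{frozen}. The oscillation of $v$ at scale $\theta$ is at least $\theta^\alpha$, and at most $C\theta$. This is a contradiction for small $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{onescale}]
Combine Theorem \ref{iteration} with Lemmas \ref{Lthree}--\ref{holder}, and note that regularity of a point does not depend on the inertial frame.
\end{proof}

\section{Partial regularity}\label{partial}

Let $Q_r(t_0,x_0)=(t_0-r^2,t_0+r^2)\times B_r(x_0)$, and let $\mathcal P^s$ be the Hausdorff measure built from these cylinders. We can now state the main result of the paper.

\begin{theorem}\label{main}
Let $\gamma>3$, and let $(\rho,u)$ be a suitable weak solution to \eqref{mass}$\&$\eqref{momentum} in an open set $\mathcal O\subset\R\times\R^3$.

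{\rm(i)} A point $(t_0,x_0)\in\mathcal O\setminus\mathcal V$ is regular provided that
\begin{align}\label{limsup}
\lim_{r\to0}\frac1{r^{1+3/\gamma}}\iint_{Q_r(t_0,x_0)}|\nabla u|^2\,dx\,dt=0.
\end{align}

{\rm(ii)} The singular set $\Sigma$ is relatively closed in $\mathcal O$, and $\mathcal P^{1+3/\gamma}(\Sigma\setminus\mathcal V)=0$.
\end{theorem}

\begin{remark}
At every time, the slice of $\Sigma\setminus\mathcal V$ has Hausdorff dimension at most $1+3/\gamma<2$. So the density cannot blow up along a surface away from vacuum. Smoothness at regular points cannot be expected, because discontinuities of the density persist (see \cite{Hoff,Hoff2}).
\end{remark}

The condition \eqref{limsup} involves neither the pressure nor the mean velocity. The next lemma controls both. Its point is that $A$ may be arbitrarily large.

\begin{lemma}\label{pressuredecay}
There exists $\theta\in(0,1/256]$ such that, for every $A_0\in(0,1]$, there is $\bar\eps>0$ with the following property. Let $(\rho,u,m)$ solve \eqref{frame} in $(-1,1)\times B_R$, where $R\ge2$ and $\rho\ge R^{-2}$. Suppose that
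\begin{align*}
\int_{-1}^1\big(\|u\|_*^2+R^{-2}|m|^2\big)dt\le\eps\le\bar\eps,\qquad\int_{-1}^1\!\int_{B_R}PP_A\le A^2
\end{align*}
for some $A\ge A_0$. Then there is a constant vector $m_0$ such that
\begin{align}\label{mean}
\|m-m_0\|_{L^2(-1,1)}\le C(A_0)\,\eps^{1/6}A^{2/3}.
\end{align}
Moreover,
\begin{align}\label{Pdecay}
\int_{-\theta}^\theta\int_{B_{R/4}}PP_{A/\theta}\le\frac14\theta^\sigma A^2.
\end{align}
\end{lemma}
\begin{proof}
We write $C'$ for constants that may depend on $A_0$ and $\theta$, and $C$ for those that do not. The hypothesis gives $\int\|P\|_{L^1+L^2}\,dt\le CA$.

\medskip\noindent{\it Step 1. The density.}
The function $b_0=\min\big((P/A)^2,(P/A)^{1/2}\big)$ is admissible, and $b_0+b_0^2\le2PP_A/A^2$. By \eqref{transport},
\begin{align}\label{bzero}
\esssup_{|t|<1}\int_{B_{3R/4}}b_0\,dx\le C.
\end{align}
Split $\rho=\rho_l+\rho_h$ at the level $P=A$, and let $a=\min(\gamma/2,3)>3/2$. Then on $B_{3R/4}$,
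\begin{align}\label{rhoA}
\|\rho_l\|_{L^{2\gamma}\cap L^\infty}+\|\rho_h\|_{L^{3/2}\cap L^a}\le CA^{1/\gamma}.
\end{align}

\medskip\noindent{\it Step 2. The mean velocity.}
Let $\phi$ be the fourth power of a cutoff function supported in $B_{3R/4}$ and equal to $1$ on $B_{R/2}$. Then $|\nabla\phi|\le C\phi^{3/4}/R$. Define
\begin{align*}
\mathsf M=\int\rho\phi\,dx,\qquad U=\frac1{\mathsf M}\int\rho\phi\tilde u\,dx,\qquad\mathsf N=\frac1{\mathsf M}\int\rho\phi^{1/2}|u|^2\,dx.
\end{align*}
We have $\mathsf M\ge cR$ and $\int|u|^4\le CR\|u\|_6^4$. By \eqref{rhoA},
\begin{align*}
\mathsf N\le\mathsf M^{-1/2}\Big(\int\rho_l|u|^4\Big)^{1/2}+\mathsf M^{-1}\|\rho_h\|_{3/2}\|u\|_6^2\le C'A^{1/\gamma}\|u\|_6^2.
\end{align*}
The Cauchy-Schwarz inequality gives $|U-m|\le\mathsf M^{-1}\int\rho\phi^{3/4}|u|\le\mathsf N^{1/2}$. By \eqref{frame},
\begin{align*}
\mathsf MU'=\int\rho(\tilde u-U)(u\cdot\nabla\phi)\,dx+\int\big(P\nabla\phi-\bS(u)\nabla\phi\big)dx.
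\end{align*}
Therefore $|U'|\le C\mathsf N+CR^{-1/2}(\|\nabla u\|_2+\|P\|_{L^1+L^2})$. It follows that
\begin{align*}
\|m-U(0)\|_{L^2}\le C'(\eps^{1/2}A^{1/\gamma}+AR^{-1/2}).
\end{align*}
We also know that $\|m\|_{L^2}\le\eps^{1/2}R$. Since $\min(AR^{-1/2},\eps^{1/2}R)\le\eps^{1/6}A^{2/3}$, \eqref{mean} holds with $m_0=U(0)$ or with $m_0=0$. No constant in this step depends on $\theta$. From now on, we replace $m$ by $m-m_0$.

\medskip\noindent{\it Step 3. The pressure.}
Let $K=A/\theta^2$ and $b=\min(P^2/A,P,K)$. By \eqref{bzero}, $\|b\|_{L^1\cap L^\infty}\le C'A$ on $B_{3R/4}$. Apply Lemma \ref{flux} on this ball, with $\chi$ supported in $B_{R/2}$ and equal to $1$ on $B_{R/4}$. Since $1/\gamma+2/3<1$, \eqref{mean} and \eqref{rhoA} give
\begin{align*}
\int(|I|+|J|)\,dt\le C'A^{1/\gamma}\cdot\eps^{1/6}A^{2/3}\cdot A\le C'\eps^{1/6}A^2.
\end{align*}
The terms of \eqref{fluxid} containing $\divg u$ contribute at most $C'\eps^{1/2}A^2$.

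Let $\zeta(t)$ be a cutoff function in $(-1,1)$ equal to $1$ on $(-1/2,1/2)$. Put
\begin{align*}
T=\iint\zeta\chi Pb,\qquad S=\esssup_{|t|<1}\|\chi b\|_2.
\end{align*}
Since $\|\omega*(\chi b)\|_{L^2\cap L^\infty}\le CS$, \eqref{fluxid} yields
\begin{align*}
T\le CAS+C'\eps^{1/6}A^2.
\end{align*}
On the other hand, \eqref{transport} for $b^2$ shows that $\|\chi b\|_2^2$ varies in time by at most $C'\eps^{1/2}A^2$. As $b\le P$, this gives $S^2\le T+C'\eps^{1/2}A^2$. Hence $T+S^2\le CA^2$, provided that $\bar\eps$ is small in terms of $A_0$ and $\theta$.

Finally, $PP_{A/\theta}$ is at most $A^2b_0$ where $P\le A$, at most $b^2$ where $A<P\le K$, and equal to $\theta Pb$ where $P>K$. So the left side of \eqref{Pdecay} is at most $C\theta A^2$. Since $\sigma<1$, it remains to choose $\theta$ with $C\theta^{1-\sigma}\le1/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(i) Let $(t_0,x_0)=(0,0)$, and let $\rho\ge\underline\rho$ near the origin, with $0<\underline\rho\le1$. For small $r$, put $\tau=\eps_0\underline\rho r^2$. Let $\bar u_r(t)$ denote the mean of $u(t)$ over $B_r$.

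Fix a small $r_0$ and let $r_j=2^{-j}r_0$. By Poincar\'e's inequality,
\begin{align*}
|\bar u_{2r}(t)|\le|\bar u_{r_0}(t)|+C\sum_{j\ge0,\ r_j\ge2r}r_j^{-1/2}\|\nabla u(t)\|_{L^2(B_{r_j})}.
\end{align*}
By \eqref{limsup}, the $L^2(-\tau,\tau)$-norm of the $j$-th term is at most $Cr_j^{\sigma-1/2}$, which is summable. Each of these norms tends to zero with $\tau$. Therefore,
\begin{align}\label{meanzero}
\int_{-\tau}^\tau|\bar u_{2r}|^2\,dt\to0\qquad\text{as }r\to0.
\end{align}

Use the frame $X(t)=\int_0^t\bar u_{2r}\,dt'$. By \eqref{meanzero}, $|X|\le r/8$ on $(-\tau,\tau)$ for small $r$. Rescale the cylinder $(-\tau,\tau)\times B_r$ of this frame by \eqref{scaling}. We obtain a suitable solution to \eqref{frame} in $(-1,1)\times B_R$, where $R\to\infty$ as $r\to0$ and $\rho\ge1/(\eps_0R^2)$. By the Sobolev-Poincar\'e inequality, \eqref{limsup} and \eqref{meanzero}, it satisfies
\begin{align}\label{tozero}
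\int_{-1}^1\big(\|u\|_*^2+R^{-2}|m|^2\big)dt\to0\qquad\text{as }r\to0.
\end{align}

Let $\mathrm H(r,A)$ be the statement that, in the original variables,
\begin{align*}
\tau^{-\sigma}\int_{-\tau}^\tau\int_{B_{2r}}PP_{A/\tau}\le A^2.
\end{align*}
For fixed $r$, it is true for large $A$. If it is true for some $A$, it is true for every larger $A$. Take $A_0=\eps_0/2$. For all small $r$ and all $A\ge A_0$, \eqref{tozero} and \eqref{Pdecay} show that $\mathrm H(r,A)$ implies $\mathrm H(\sqrt\theta r,A/2)$. Here we use $2\sqrt\theta r\le r/8$ and $|X|\le r/8$. Consequently, $\mathrm H(r,A_0)$ holds along a sequence $r\to0$.

Along this sequence, the rescaled solution satisfies
\begin{align*}
\iint PP_1\le A_0^{-1}\iint PP_{A_0}\le\frac{\eps_0}2.
\end{align*}
By \eqref{mean} and \eqref{tozero}, we also have $\int(\|u\|_*^2+|m-m_0|^2)\,dt\to0$. So Assumption \ref{small} eventually holds for $(\rho,u,m-m_0)$ with $\eps=\eps_0$. By Theorem \ref{onescale}, the origin is regular.

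(ii) The set of regular points is open by definition. By (i), \eqref{limsup} fails at every point of $\Sigma\setminus\mathcal V$. Since $|\nabla u|^2$ is locally integrable, the Vitali covering argument of \cite{CKN} shows that the set where \eqref{limsup} fails has zero $\mathcal P^{1+3/\gamma}$ measure.
\end{proof}

\section{An application to flows with large data}\label{application}

We end by showing that Theorem \ref{main} applies for all data of finite energy.

\begin{theorem}\label{existence}
Let $\gamma>3$ and $T>0$, and let $D\subset\R^3$ be a smooth bounded domain. Let $0\le\rho_0\in L^\gamma(D)$, and let $q_0$ vanish on $\{\rho_0=0\}$ and satisfy $|q_0|^2/\rho_0\in L^1(D)$. Then \eqref{mass}$\&$\eqref{momentum}, with $(\rho,\rho u)|_{t=0}=(\rho_0,q_0)$ and $u|_{\partial D}=0$, has a finite energy weak solution in the sense of \cite{FNP} that is suitable in $(0,T)\times D$. In particular, it satisfies \eqref{headline}.
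\end{theorem}
\begin{proof}
We add a friction force $f=\delta|u|^{k-2}u$ to the scheme of \cite{FNP}:
\begin{eqnarray}\label{scheme}
\left\{\begin{aligned}
&\partial_t\rho+\divg(\rho u)=\eps\Delta\rho,\\
&\partial_t(\rho u)+\divg(\rho u\otimes u)+\eps(\nabla\rho\cdot\nabla)u-\cL u+\nabla P_\delta=-f.
\end{aligned}\right.
\end{eqnarray}
In this proof only, $P_\delta=\rho^\gamma+\delta\rho^\beta$, with $\beta$ large as in \cite{FNP}, and $k>\beta+5$. The boundary conditions and the regularized data are those of \cite{FNP}.

For $f=0$, it is proved in \cite{FNP} that the Galerkin limit, the limit $\eps\to0$ and the limit $\delta\to0$, taken in this order, produce a finite energy weak solution. In each limit, $\rho$ converges in $L^1$ and in $C_{weak}(L^\gamma)$, $u$ converges weakly in $L^2(H^1)$, and $\rho u$ and $\rho u\otimes u$ converge weakly to the corresponding products. So $\sqrt\rho\,u$ converges strongly in $L^2$. Moreover, $\|\rho\|_{L^{\beta+1}}$ and $\sqrt\eps\|\nabla\rho\|_{L^2}$ are bounded uniformly in $\eps$, and $\delta\rho^\beta\to0$ in $L^1$ in the last limit.

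The friction adds $\delta\iint|u|^k$ to the dissipation, so $\|f\|_{L^{k'}}\le C\delta^{1/k}$, where $k'=k/(k-1)$. In the pressure estimates of \cite{FNP}, $f$ is paired with uniformly bounded test functions. In the identities for the effective viscous flux, it is paired with uniformly convergent ones. Hence all the above statements remain true. As $\eps\to0$, the force is replaced by its weak limit, which disappears as $\delta\to0$. It remains to verify \eqref{LEI}.

\medskip\noindent{\it Fixed $\eps$ and $\delta$.}
The Galerkin solutions satisfy $\frac d{dt}\int\log\rho\ge-\|u\|_2^2/(4\eps)$. So their limit has $\rho>0$ a.e. The velocities therefore converge a.e., and the limit solves \eqref{scheme}. Since $u\in L^k$ with $k>5$, linear parabolic theory \cite{LSU} gives $\rho\in L^\infty$, $\nabla\rho\in L^k$ and $\partial_t\rho,\nabla^2\rho\in L^2$.

Then $\partial_t(\rho u)\in L^2(H^{-1})+L^{k'}(L^{k'})$. So we can multiply the momentum equation by $u$, after mollifying in time. The commutator vanishes in the limit because $\partial_t\rho\in L^2$ and $u\in L^4$. Put $H_\delta=\rho^\gamma/(\gamma-1)+\delta\rho^\beta/(\beta-1)$ and $e_\delta=\rho|u|^2/2+H_\delta$. Dropping two nonnegative terms, we get
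\begin{align}\label{LEIapprox}
\partial_te_\delta+\divg\big((e_\delta+P_\delta)u-\bS(u)u\big)+\bS(u):\nabla u\le\eps\divg\Big(\nabla H_\delta-\frac12|u|^2\nabla\rho\Big).
\end{align}

\medskip\noindent{\it The limit $\eps\to0$.}
The right side of \eqref{LEIapprox} tends to zero in the sense of distributions. Since $k>\beta+1$, the functions $e_\delta$ and $P_\delta$ converge strongly in $L^{k'}$, while $u$ converges weakly in $L^k$. So $(e_\delta+P_\delta)u$ converges weakly to the corresponding product.

\medskip\noindent{\it The limit $\delta\to0$.}
The proof of Lemma \ref{flux} for bounded $b$ does not use the form of the pressure. Apply it locally with $b=\min(P_\delta^\alpha,j)$ and $q=1/\alpha$, where
\begin{align*}
\frac13<\alpha<\min\Big(\frac13+\frac1k,\ \frac23-\frac1\gamma\Big).
\end{align*}
Then $a<\min(\gamma,6)$, and $b$ is bounded in $L^\infty(L^q)$. The extra term $\iint f\cdot W$ is bounded because $W$ is bounded in $L^\infty(L^k)$. Letting $j\to\infty$, we find that $P_\delta$ is bounded in $L^{1+\alpha}_{loc}$, and $1+\alpha>4/3$.

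Also, $\rho|u|^2$ is bounded in $L^\infty(L^1)\cap L^1(L^{3\gamma/(\gamma+3)})$, and $3\gamma/(\gamma+3)>3/2$. By interpolation, $e_\delta\to e$ and $P_\delta\to P$ strongly in $L^2(L^{6/5})$, locally. Hence $(e_\delta+P_\delta)u\rightharpoonup(e+P)u$.

\medskip\noindent{\it The viscous terms.}
Choose a diagonal sequence $(\rho_n,u_n)$ of solutions to \eqref{scheme} along which the weak limits above hold, the right side of \eqref{LEIapprox} tends to zero, and $\rho_n\to\rho$ in $L^\infty(W^{-1,3})$. For every test function $\phi$, we have $\iint\phi\rho_n|u_n-u|^2\to0$. Since $|u_n-u|^2$ is bounded in $L^1(W^{1,3/2})$, we may replace $\rho_n$ by $\rho$ in this limit.

Thus $u_n\to u$ in $L^2_{loc}$ outside $\mathcal V$, and $\bS(u_n)u_n\rightharpoonup\bS(u)u$ there. The dissipation is weakly lower semicontinuous. So \eqref{LEIapprox} yields \eqref{LEI} outside $\mathcal V$, and the proof is complete.
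\end{proof}

\end{document}
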